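\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,eucal}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\thmref}[1]{Theorem~\ref{#1}}
\nc{\propref}[1]{Proposition~\ref{#1}}
\nc{\lemref}[1]{Lemma~\ref{#1}}
\nc{\secref}[1]{Sect.~\ref{#1}}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\wt}{\widetilde}
\nc{\bK}{{\mathbf K}}
\nc{\bO}{{\mathbf O}}
\nc{\bB}{{\mathbf B}}
\nc{\bM}{{\mathbf M}}
\nc{\BA}{{\mathbb A}}
\nc{\BC}{{\mathbb C}}
\nc{\BG}{{\mathbb G}}
\nc{\BR}{{\mathbb R}}
\nc{\BT}{{\mathbb T}}
\nc{\BZ}{{\mathbb Z}}
\nc{\CA}{{\mathcal A}}
\nc{\CB}{{\mathcal B}}
\nc{\cD}{{\mathcal D}}
\nc{\CM}{{\mathcal M}}
\nc{\CO}{{\mathcal O}}
\nc{\CS}{{\mathcal S}}
\nc{\CW}{{\mathcal W}}
\nc{\CZ}{{\mathcal Z}}
\nc{\fa}{{\mathfrak a}}
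\nc{\fg}{{\mathfrak g}}
\nc{\fj}{{\mathfrak j}}
\nc{\fl}{{\mathfrak l}}
\nc{\fm}{{\mathfrak m}}
\nc{\fn}{{\mathfrak n}}
\nc{\fr}{{\mathfrak r}}
\nc{\fX}{{\mathfrak X}}
\nc{\sF}{{\mathsf F}}
\nc{\sH}{{\mathsf H}}
\nc{\Bun}{\on{Bun}}
\nc{\End}{\on{End}}
\nc{\Hom}{\on{Hom}}
\nc{\Ext}{\on{Ext}}
\nc{\Aut}{\on{Aut}}
\nc{\Sym}{\on{Sym}}
\nc{\Eis}{\on{Eis}}
\nc{\gr}{\on{gr}}
\nc{\tr}{\on{tr}}
\nc{\rk}{\on{rk}}
\nc{\Av}{\operatornamewithlimits{Av}}
\nc{\eps}{\varepsilon}

\begin{document}

\title[Vector bundles on a curve over a local field]
{Vector bundles on a curve over a local field: \\
the Schwartz space and its spectrum in depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

\ssec{}

Let $\bK$ be a non-archimedean local field. In \cite{GK} Gaitsgory and Kazhdan
defined locally constant compactly supported distributions on an algebraic stack
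over $\bK$. For the stack of $G$-bundles on a curve, their construction gives
representations of $G(\bK((t)))$ that play the role of automorphic forms. They
computed one example: the projective line with two marked points leads to the
regular bimodule over the double affine Hecke algebra.

\medskip

At the critical level, the unramified part of this theory is the Schwartz space
$\CS$ of half-densities on $\Bun_G(\bK)$. It carries commuting Hecke operators
\cite{BK1}, whose spectrum is the subject of the analytic Langlands program
\cite{EFK1}. Over $\BC$ this program predicts that the eigenvalues correspond to
opers with real monodromy. Over $\bK$, Braverman and Kazhdan \cite{BK2} ask for a
description of the eigenvalues by Galois data, without proposing one. They
observe that for a curve with good reduction a small part of the spectrum should
come from cusp forms on the special fiber.

\medskip

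The eigenvalues were studied for $PGL_2$ on the projective line with four marked
points in \cite{Ko} and \cite{EFK2}. The inclusion of Schwartz half-densities
among the square-integrable ones, conjectured in \cite{BK2}, was established for
$PGL_2$ on the marked projective line in \cite{KP}. In higher genus, \cite{BKP}
treats the regularity of Schwartz densities in rank $2$, and \cite{BKPW} compares
the Hecke operators with their analogues over finite rings.

\ssec{}

In this paper we compute the space $\CS$ for $G=GL_n$, and we answer the question
of Braverman and Kazhdan in depth zero. The curve $X$ has good reduction and genus
$g\geq 2$, and the bundles have degree $d$ prime to $n$. There is no restriction
on the characteristic of $\bK$ or of its residue field $k={\mathbb F}_q$. The
paper has three parts.

\medskip

The first part consists of Sections \ref{sect half}--\ref{sect span}. The space
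$\CS$ is the union of the Hecke-stable subspaces $\CS_m$ that come from functions
on the set of bundles modulo the $m$-th power of the maximal ideal. We call $\CS_1$
the part of depth zero. We construct an explicit orthogonal basis of every $\CS_m$,
and deduce in \thmref{dimension} that $\CS$ embeds into $L^2$ and that
$$\dim \CS_m=q^{(m-2)N}\cdot |\CM(k)|,\qquad N=n^2(g-1)+1,$$
where $\CM$ is the moduli space of stable Higgs bundles on the special fiber $X_k$.
Thus the Weyl law for the Hitchin system over $\bK$ holds with no error term.

\medskip

In the second part, \secref{sect Hall}, we determine the kernel of the map from
automorphic functions on $X_k$ to $\CS$. By \thmref{cocenter}, it is the space of
commutators in the Hall algebra of $X_k$.

\medskip

The third part, Sections \ref{sect spectrum} and \ref{sect proof}, contains the
main result, \thmref{main}. The Hecke operators act on $\CS_1$ with simple
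spectrum. Their eigenvalues correspond bijectively to the {\it balanced}
semi-simple $\ell$-adic local systems $\sigma$ of rank $n$ on $X_k$ which have no
self-twist, taken up to twist. If no irreducible constituent of $\sigma$ is
repeated or accompanied by its Tate twist, being balanced means that
\begin{equation} \label{Bethe}
\Lambda\bigl(\Hom(\sigma',\sigma'')\bigr)=\Lambda\bigl(\Hom(\sigma'',\sigma')\bigr)
\quad\text{for every decomposition } \sigma=\sigma'\oplus\sigma'',
\end{equation}
where $\Lambda$ is the completed $L$-function at $s=0$. The general definition is
given in \secref{balanced}.

So the spectrum consists of the cusp forms together with a finite set, which the
Bethe-type equations \eqref{Bethe} cut out of the Eisenstein families. For unitary
$\sigma$ these equations say that the $L$-values in question are real; this is what
takes the place of real monodromy. It also follows that the number of balanced
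local systems in the spectrum equals the number of geometrically indecomposable
bundles of rank $n$ and degree $d$ on $X_k$. In the count of irreducible local
systems (\cite{Dr}, \cite{De}, \cite{Yu}) the latter number appears together with
correction terms. These terms are thus accounted for by the reducible balanced
local systems.

\medskip

We do not treat bad reduction or degrees not prime to $n$, and we do not identify
the eigenvalues on $\CS_m$ for $m>1$.

\ssec{}

The map from functions on integral points to $\CS$ is taken from \cite{BK2}. Our
basis vectors are global analogues of the strata of Bushnell--Kutzko \cite{BuK} and
Moy--Prasad \cite{MP}, and their orthogonality is modelled on the computation of
the intertwining of strata. The proof that they span follows Langton's algorithm
for semi-stable reduction \cite{Lan}. The third part uses the Langlands
correspondence for $X_k$ \cite{Laf}, the description of the Hall algebra by
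Kapranov, Schiffmann and Vasserot \cite{KSV}, a global form of the derivatives of
Bernstein and Zelevinsky, and the exchange of roots of \cite{GRS}.

\ssec{Notation}

Let $\bO\subset\bK$ be the ring of integers and $\varpi$ a uniformizer. We fix a
character $\psi$ of $\bK/\bO$ which is non-trivial on $\varpi^{-1}\bO/\bO$.

The curve $X$ is smooth and projective over $\bO$, with geometrically connected
fibers $X_\bK$ and $X_k$ of genus $g\geq 2$. We write $\omega$ for its relative
canonical bundle and $\xi$ for the generic point of $X_k$. The word ``locally''
refers to the Zariski topology of the formal completion of $X$ along $X_k$. Formal
objects are algebraized by Grothendieck's existence theorem.

For vector bundles, $\Hom$ and $\End$ denote sheaves. For a coherent sheaf $\fm$
killed by a power of $\varpi$ we define $\chi(\fm)$ by
$q^{\chi(\fm)}=|H^0(\fm)|/|H^1(\fm)|$. For bundles $A,B$ on $X_k$ we set
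$\chi(A,B)=\chi(\Hom(A,B))$, so that
\begin{equation} \label{RR}
\chi(A,B)+\chi(B,A)=2(1-g)\rk A\cdot\rk B.
\end{equation}
The symbol $\Av$ denotes the average over a probability space.

\section{Half-densities on the stack of bundles} \label{sect half}

\ssec{}

For the time being the degree $d$ is arbitrary. Let $\Bun$ be the stack of bundles
of rank $n$ and degree $d$ on $X$. For a smooth map $Z\to\Bun_\bK$ from a variety,
consider the locally constant compactly supported sections of
$|\omega_Z|\otimes|\omega_{\Bun}|^{-1/2}$ on $Z(\bK)$. The Schwartz space $\CS$ is
generated by these sections, each being identified with its direct image under any
smooth map $Z\to Z'$ over $\Bun_\bK$; cf. \cite{GK}, Sect. 6, and \cite{BK2},
Sect. 2.

Let $\bM$ be the $\bK$-analytic manifold of isomorphism classes of geometrically
stable bundles of rank $n$ and degree $d$ on $X_\bK$. Away from a set of measure
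zero, $Z(\bK)$ maps to $\bM$. Integration along the fibers, when it converges,
turns an element of $\CS$ into a half-density on $\bM$.

\ssec{Lattices and norms} \label{norms}

A {\it lattice} in a bundle $E$ on $X_\bK$ is an extension of $E$ to a bundle on
$X$. Since $X$ is a regular surface, this is the same as an $\CO_{X,\xi}$-lattice in
the generic fiber of $E$. Inclusions and intersections of lattices can be computed
at $\xi$.

A {\it norm} $y$ on $E$ is a decreasing family of lattices $E_{y,r}$, $r\in\BR$,
such that $E_{y,r+1}=\varpi E_{y,r}$ and $E_{y,r-\eps}=E_{y,r}$ for small $\eps>0$.
Sections of $E_{y,r}$ are said to have valuation $\geq r$. We write $r+$ for
$r+\eps$ with $\eps$ small. Using multiplication by $\varpi$, we form
$$\gr_yE=\bigoplus_{r\in\BR/\BZ}E_{y,r}/E_{y,r+}.$$
This is a graded bundle on $X_k$ of the same rank and degree as $E$. The $r$ that
occur in it are the {\it weights} of $y$. A lattice is the same as a norm with
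integral weights.

Locally a normed bundle is a direct sum of normed line bundles. The norm $y$
induces a norm on $\End(E)$, whose lattices we denote by $\fg_{y,r}$, and
$\fg_{y,r}/\fg_{y,r+}=\End(\gr_yE)_r$.

\ssec{Integral models}

An {\it order} is a lattice $\fa\subset\End(E)$ which is a unital subring. A
{\it nil-lattice} is a lattice $\fj\subset\End(E)$ such that $\fj^2\subset\fj$ and
$\fj^b\subset\varpi\fj$ for $b\gg0$. The groups $\fa^\times$ and $1+\fj$ define
smooth affine group schemes over $X$, equal to $GL(E)$ over $X_\bK$.

If $\fl$ is an order or a nil-lattice, let $\Bun_\fl$ be the stack of torsors under
this group scheme. It is smooth over $\bO$, and its generic fiber is the stack of
bundles of rank $n$. Let $\bB(\fl)$ be the groupoid of its $\bO$-points of degree
$d$. A point $t\in\bB(\fl)$ defines a twist $E^t$ of $E$, and a twist of every
structure preserved by the group. The lattice $\det R\Gamma(X,\fl^t)$ defines a
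density $|\omega_t|$ at the point $E^t$. We write $|\omega_y|$ for the density
defined by $\fg_{y,0}$. If $\fl'\subset\fl$ and $t'\in\bB(\fl')$ is a reduction of
$t\in\bB(\fl)$, then
\begin{equation} \label{Jacobian}
|\omega_{t'}|=q^{-\chi(\fl^t/\fl'{}^{t'})}\cdot|\omega_t|.
\end{equation}

A {\it test function} on $\bB(\fl)$ is the pull-back of a finitely supported
function on $\Bun_\fl(\bO/\varpi^b)$ for some $b$. Given a test function $f$,
choose a smooth map $Z\to\Bun_\fl$, with $Z$ affine, to which the points of its
support lift. Consider the function on $Z(\bO)$ whose value over $t$ is $f(t)$
divided by the volume of the fiber $Z_t(\bO)$. We denote its integral by $\int f$.
The integral structures trivialize the bundles of densities, so this function also
defines an element
$$[f]\in\CS.$$
By passing to fiber products one sees that neither depends on $Z$, and that any
locally constant function on $Z(\bO)$ defines the same element of $\CS$ as its
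integral along the fibers. By Weil's formula, the measure on $\bB(\fl)$ projects to
the counting measure on the groupoid $\Bun_\fl(\bO/\varpi^b)$, multiplied by
$q^{\chi(\fl/\varpi^b\fl)}$.

\begin{lem} \label{push}
{\em (a)} Let $\fl'\subset\fl$, and let $f'$ be a test function on $\bB(\fl')$. Then
$[f']=[f]$, where the ``direct image'' $f$ is the following sum over the reductions
of $t$:
$$f(t)=\sum_{t'}q^{-\chi(\fl^t/\fl'{}^{t'})/2}f'(t').$$

\noindent{\em (b)} Let $\fl$ be an order and $c=(1-q^{-1})^{-1}$. The half-density
attached to $[f]$ is $E'\mapsto c\sum_tf(t)|\omega_t|^{1/2}$, and
$\int f=c\int_\bM\sum_tf(t)|\omega_t|$. Both sums are over the isomorphism classes
of $t$ with $E^t\simeq E'$.
\end{lem}

\begin{proof}
For (a), choose a chart $Z$ of $\Bun_\fl$ and a chart $Z'$ of
$Z\times_{\Bun_\fl}\Bun_{\fl'}$. The map $Z'_\bK\to Z_\bK$ is smooth, and the fiber
of $Z'(\bO)\to Z(\bO)$ at a point above $t$ is a disjoint union indexed by the
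reductions $t'$. It remains to integrate along this fiber and use \eqref{Jacobian}.

For (b), the fiber of $Z(\bO)$ over $E'\in\bM$ is the disjoint union of the
$Z_t(\bO)/\Aut(t)$, and $\Aut(t)=\bO^\times$.
\end{proof}

The next lemma says that twisting by a random torsor preserves the measures that
we shall meet.

\begin{lem} \label{random}
{\em (a)} For a nil-lattice $\fj$ the measure on $\bB(\fj)$ has mass $1$. If
$\fj/\fj^2\to\fm$ is a map of coherent sheaves with finite cokernel, the class of
$t\in\bB(\fj)$ is uniformly distributed in $H^1(\fm)$.

\smallskip

\noindent{\em (b)} Consider the isomorphism classes of bundles $E\in\bM$ equipped
with norms $y_0,\dots,y_l$ of prescribed weights, with the measure
$|\omega_{y_0}|^{1/2}|\omega_{y_l}|^{1/2}$. Let $\fj$ be either
$\bigcap_i\fg_{y_i,0+}$, or $\bigcap_i\fg_{y_i,a}$ for a fixed $a>0$. The integral
of a function does not change if the function is replaced by its average over the
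twists by $t\in\bB(\fj)$.
\end{lem}

\begin{proof}
Modulo $\varpi^b$, the group $1+\fj$ is a successive central extension of coherent
sheaves. These sheaves have no $H^2$. So the lifts of any torsor along an extension
by $\fm'$ form a groupoid of mass $q^{-\chi(\fm')}$. Since
$H^1(\fj/\fj^2)\to H^1(\fm)$ is surjective, this proves (a).

The collections that are locally isomorphic to a given one form $\bB(\fa)$, where
$\fa=\bigcap_i\fg_{y_i,0}$, and $\fj$ is a two-sided ideal in $\fa$. By
\lemref{push}(b) and \eqref{Jacobian}, our measure is the measure of $\bB(\fa)$
times a factor given by Euler characteristics. This factor is not changed by
twisting with the pro-unipotent group $1+\fj$. The twists of a point form a fiber
of the map from $\bB(\fa)$ to the groupoid of $(\fa/\fj)^\times$-torsors. So (b) is
Fubini's theorem for counting measures on groupoids.
\end{proof}

\ssec{}

Let $\CS_m\subset\CS$ consist of the elements $[f]$, where $f$ is a finitely
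supported function on $\Bun(\bO/\varpi^m)$. We have
$$\CS=\bigcup_{m\geq1}\CS_m.$$
Indeed, let $Z\to\Bun_\bK$ be smooth and $z\in Z(\bK)$. The bundle at $z$ has a
lattice, which lifts to an $\bO$-point of a chart $Z'$ of $\Bun$. A section supported
near $z$ is then the direct image of a section on $Z\times_{\Bun}Z'_\bK$ supported
over $Z'(\bO)$.

\begin{prop} \label{convergence}
For every element of $\CS$ the integrals along the fibers converge absolutely
almost everywhere on $\bM$, and define an element of $L^2(\bM)$.
\end{prop}

The proof is given in \secref{sect conv}. We denote the scalar product of
$L^2(\bM)$ by $(\cdot,\cdot)$.

Let now $d$ be prime to $n$, and let $\CM$ be the moduli space of stable Higgs
bundles of rank $n$ and degree $d$ on $X_k$. It is smooth of dimension $2N$.

\begin{thm} \label{dimension}
If $d$ is prime to $n$, the map $\CS\to L^2(\bM)$ is injective with dense image, and
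$\dim\CS_m=q^{(m-2)N}\cdot|\CM(k)|$ for all $m\geq1$.
\end{thm}

\section{Proof of \propref{convergence}} \label{sect conv}

\ssec{}

Every test function on $\Bun(\bO)$ is bounded by a multiple of the characteristic
function of the lattices whose reduction lies in a finite set $\Omega$. By
\lemref{push}(b), we must show that the triples $(E,L,L')$, where $L,L'$ are
lattices with reductions in $\Omega$, have finite volume for
$|\omega_L|^{1/2}|\omega_{L'}|^{1/2}$. Here each lattice is taken up to homothety.

At $\xi$ we can write $L=\bigoplus L_i$ and $L'=\bigoplus\varpi^{-\lambda_i}L_i$, with
$\lambda_1>\dots>\lambda_r=0$. Fix the $\lambda_i$ and the ranks $n_i$ of the $L_i$.
The case $r=1$ is clear. For $u\in\BR^r$ let $y_u$ be the norm obtained from $L$ by
increasing the valuation on the $i$-th summand by $u_i$. If
$0\leq u_i-u_j\leq\lambda_i-\lambda_j$ for all $i<j$, this norm does not depend on the
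decomposition.

Let $u$ run along a generic segment from a point near $\eps\lambda$ to a point near
$(1-\eps)\lambda$. The differences $u_i-u_j$, $i<j$, increase, and they cross
integers one at a time. The number of crossings is
$\ell=\sum_{i<j}(\lambda_i-\lambda_j-1)$. Choosing a point before, between and after
the crossings, we get a chain of norms $y_0,\dots,y_\ell$. For each of them
$\gr E=A_1\oplus\dots\oplus A_r$, with $\rk A_i=n_i$ and with distinct weights.

At a crossing of the pair $i<j$, the two pieces merge into an extension
$$0\to A_j\to Q\to A_i\to0.$$
The next norm is determined by a subbundle $A'_i\subset Q$ that maps to $A_i$
injectively, with a cokernel of finite length $\delta$. The new pieces are $A'_i$
and $A'_j=Q/A'_i$.

\ssec{}

The degrees of the bundles $A_1\oplus\dots\oplus A_j$ do not increase along the
chain, and at a crossing at least one of them drops by $\delta$. At the beginning
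they are degrees of subbundles of $L/\varpi L$, and at the end they are degrees of
quotients of $L'/\varpi L'$. Hence all these degrees, and the sum of the numbers
$\delta$ along the chain, are bounded by a constant $D$ depending only on $\Omega$.

It follows that $\gr_{y_0}E$ ranges over a finite set, and that the ratios
$|\omega_L|/|\omega_{y_0}|$ and $|\omega_{L'}|/|\omega_{y_\ell}|$ are bounded. We keep
only the condition on $\gr_{y_0}E$. Let $v_l$ be the volume, for
$|\omega_{y_0}|^{1/2}|\omega_{y_l}|^{1/2}$, of the partial chains $(E,y_0,\dots,y_l)$
with prescribed numbers $\delta$. The volume $v_0$ is finite and bounded
independently of $\lambda$.

We compare $v_{l+1}$ with $v_l$. Let $\fj=\bigcap_{l'\leq l}\fg_{y_{l'},0+}$.
Twisting by $t\in\bB(\fj)$ does not change any $\gr_{y_{l'}}E$ with $l'\leq l$. It adds
to the class of the next extension $Q$ the image of $t$ under the natural map
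$\fj/\fj^2\to\Hom(A_i,A_j)$. This map is surjective at $\xi$, because the valuation
of a map from the $i$-th summand to the $j$-th decreases along the segment. By
\lemref{random}, we may therefore assume that the class of $Q$ is uniformly
distributed in $\Ext^1(A_i,A_j)$.

For a subsheaf $A'_i\subset A_i$ of colength $\delta$, the map
$\Ext^1(A_i,A_j)\to\Ext^1(A'_i,A_j)$ is surjective. So the average number of lifts
of $A'_i$ to $Q$ is $q^{\chi(A'_i,A_j)}$. The number of such subsheaves is at most
$C^\delta$, where $C$ depends only on $X_k$ and $n$. By \eqref{Jacobian},
$$|\omega_{y_{l+1}}|/|\omega_{y_l}|=q^{\chi(A_j,A_i)-\chi(A'_i,A'_j)}.$$
Combining these facts with \eqref{RR}, we get
$$v_{l+1}\leq C^\delta q^{(n_j-n_i)\delta/2}\,q^{(1-g)n_in_j}\,v_l.$$

There are at most $(1+\ell)^D$ choices for the sequence of the $\delta$'s. So the
volume attached to $\lambda$ is at most a constant times $(1+\ell)^Dq^{-\ell}$. Since
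$\ell\geq\lambda_1-1$, the sum over $\lambda$ converges. \qed

\section{Wave packets} \label{sect packets}

\ssec{}

For a coherent sheaf $\fm$ killed by a power of $\varpi$, Serre duality identifies the
group of $\CO_X$-linear maps $\fm\to\omega\otimes\bK/\bO$ with the dual of $H^1(\fm)$.
It identifies the corresponding $\Ext^1$ with the dual of $H^0(\fm)$.

A {\it symbol} on a nil-lattice $\fj\subset\End(E)$ is a linear map
$\varphi:\fj/\fj^2\to\omega\otimes\bK/\bO$. It defines a test function
$$\psi_\varphi:\bB(\fj)\to H^1(\fj/\fj^2)\to\bK/\bO\overset{\psi}\to\BC^\times.$$
We set $[E,\fj,\varphi]=[\psi_\varphi]\in\CS$.

\begin{lem} \label{relations}
Let $\fj^2\subset\fj'\subset\fj$ be lattices, and put $\fm=\fj/\fj'$.

\smallskip

\noindent{\em (a)} $[E,\fj,\varphi]=\psi_\varphi(t)\,[E^t,\fj^t,\varphi^t]$ for every
$t\in\bB(\fj)$.

\smallskip

\noindent{\em (b)} If $\varphi'$ is a symbol on $\fj'$ that kills $\fj^2$, then
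$$[E,\fj',\varphi']=q^{\chi(\fm)/2}\sum_{\varphi|_{\fj'}=\varphi'}[E,\fj,\varphi].$$

\noindent{\em (c)} For any random $t\in\bB(\fj)$ whose class is uniformly distributed
in $H^1(\fm)$,
$$[E,\fj,\varphi]=q^{-\chi(\fm)/2}\Av_t\ \psi_\varphi(t)\,
[E^t,\fj'{}^t,\varphi^t|_{\fj'{}^t}].$$

All three identities hold already for the direct images on $\bB(\fj)$.
\end{lem}

\begin{proof}
Point (a) follows from the identification $\bB(\fj^t)\simeq\bB(\fj)$.

A torsor $t\in\bB(\fj)$ has reductions to $1+\fj'$ only if its class
$\ol t\in H^1(\fm)$ vanishes, and then they form a torsor under $H^0(\fm)$. On these
reductions $\psi_{\varphi'}$ varies by the character
$H^0(\fm)\to H^1(\fj'/\fj^2)\to\BC^\times$. By duality, this character is the
obstruction to extending $\varphi'$ to $\fj$. If it is non-trivial, both sides of (b)
vanish.

Otherwise, let $\varphi$ be an extension. By \lemref{push}(a), the direct image of
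$\psi_{\varphi'}$ is
$$q^{-\chi(\fm)/2}\,|H^0(\fm)|\cdot\psi_\varphi\cdot{\mathbf 1}_{\ol t=0}.$$
Expanding ${\mathbf 1}_{\ol t=0}$ in characters of $H^1(\fm)$ gives (b). Averaging the
same formula over all twists gives (c).
\end{proof}

\ssec{Strata}

From now on $d$ is prime to $n$. Fix $m\geq1$ and an irrational number
$\eps\in(0,1/n)$, and put
$$a=m-1+\eps.$$

A {\it stratum} is a triple $s=(E,y,\varphi)$. Here $E$ is a bundle of rank $n$ and
degree $d$ on $X_\bK$, $y$ is a norm on $E$, and $\varphi$ is a section of
$\End(\gr_yE)_{-a}\otimes\omega$. Thus $h(s)=(\gr_yE,\varphi)$ is a graded Higgs bundle
on $X_k$. By the pairing $x\mapsto\varpi^{-1}\tr(\varphi x)$, giving $\varphi$ is the
same as giving a symbol on $\fg_{y,a}$ that kills $\fg_{y,a+}$. The {\it wave packet}
of $s$ is
$$w(s)=[E,\fg_{y,a},\varphi]\in\CS.$$

We call $s$ and $h(s)$ {\it stable} if every non-zero proper graded
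$\varphi$-invariant subbundle has slope $<d/n$. A non-zero map of any degree between
stable graded Higgs bundles of rank $n$ and degree $d$ is an isomorphism, and their
endomorphisms are scalars.

A stable $h$ is indecomposable. So after a shift its weights are
$0,\eps,\dots,j\eps$ for some $j<n$, and $\varphi$ lowers the weight by $\eps$. In other
words, $h$ is a stable system of Hodge bundles. Hence, up to isomorphism and shift,
the stable $h$ correspond to the points of $\CM^{\BG_m}(k)$, where $\BG_m$ acts by
scaling the Higgs field. We fix one $h$ in each class.

\begin{prop} \label{spanning}
Every wave packet is a linear combination of wave packets of stable strata.
\end{prop}

The proof is given in \secref{sect span}.

\ssec{}

Let $h$ be stable. Lifting its graded pieces to $X$, we get a stratum $(E,y,\varphi)$
with reduction $h$. Put $\fr=\fg_{y,0+}$ and $\fj=\fg_{y,a}$. The groupoid $\bB(\fr)$
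classifies strata $s$ with an isomorphism $h(s)\simeq h$. Let $\CW_h$ be the space of
functions $f$ on $\bB(\fr)$ such that
$$f(s^t)=\psi_\varphi(t)f(s)\quad\text{for all } s\in\bB(\fr),\ t\in\bB(\fj^s).$$

By \lemref{push}(a), a wave packet with reduction $h$ equals $[f]$ for a function
$f\in\CW_h$ supported on a single class of twists. These functions span $\CW_h$. A
class of twists supports at most one such function, up to a scalar.

\begin{prop} \label{orthogonal}
Let $f\in\CW_h$ and $f'\in\CW_{h'}$. Then $([f],[f'])=0$ if $h\neq h'$. If $h=h'$, it
equals $\int f\ol{f'}$ times a positive constant depending only on $h$.
\end{prop}

\begin{proof}
We have $\Aut(h)=k^\times$. So by \lemref{push} the half-density of $[f]$ is a positive
constant times
$$E\mapsto\sum f(E,y,\varphi)\,|\omega_y|^{1/2}.$$
The sum is over the strata on $E$ with reduction isomorphic to $h$, the norm being
taken up to an integral shift. By \propref{convergence}, the scalar product is an
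absolutely convergent integral over the triples $(E,y,y')$ of
$$\sum_{\varphi,\varphi'}f(E,y,\varphi)\,\ol{f'(E,y',\varphi')}.$$

We average over the twists by $t\in\bB(\fg_{y,a}\cap\fg_{y',a})$, using
\lemref{random}. A twist does not change the graded bundles, and it multiplies the
term $(\varphi,\varphi')$ by $\psi_{\varphi-\varphi'}(t)$. By Serre duality, the average
vanishes unless the two symbols agree on $\fg_{y,a}\cap\fg_{y',a}$.

Suppose they agree. At $\xi$ they glue to a functional on $\fg_{y,a}+\fg_{y',a}$,
which has the form $x\mapsto\varpi^{-1}\tr(\Phi x)$ for a rational Higgs field $\Phi$ on
$E$. This $\Phi$ has valuation $\geq-a$ for both norms, with leading terms $\varphi$ and
$\varphi'$. Let $c$ be the largest number such that $E_{y,r}\subset E_{y',r+c}$ for
all $r$. The identity of $E$ induces a non-zero map $h\to h'$ of degree $c$, which
commutes with the Higgs fields. By stability it is an isomorphism.

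Hence $h=h'$, the norm $y'$ is an integral shift of $y$, and $\varphi=\varphi'$. These
terms give a positive multiple of $\int f\ol{f'}$.
\end{proof}

\begin{prop} \label{count}
$\dim\CW_h=q^{(m-1)N}$.
\end{prop}

\begin{proof}
The classes of twists are the isomorphism classes of torsors $P$ under $1+\fr/\fj$.
Fix one, and twist $\fr$ and $\fj$ accordingly. Then $\Aut(P)=1+H^0(\fr/\fj)$, and the
twists that fix a point of the class come from $\Aut(P)$. The symbol $\varphi$ kills
$\fr\fj$. So on the twist attached to $1+x$, the function $\psi_\varphi$ is given by the
image of $x$ under
$$H^0(\fr/\fj)\to H^1(\fj/\fg_{y,a+})\overset{\varphi}\to\bK/\bO.$$

By duality, the class $P$ supports a non-zero function of $\CW_h$ if and only if
$\varphi$ extends to a linear map $\fr\to\omega\otimes\bK/\bO$. In that case there are
$|H^1(\fr/\fj)|$ extensions. An extension is the same as a section $\Phi$ of
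$(\fg_{y,-a}/\fg_{y,0})\otimes\omega$ with leading term $\varphi$. Therefore
$$\dim\CW_h=q^{\chi(\fr/\fj)}\sum_{(P,\Phi)}|\Aut(P,\Phi)|^{-1}.$$

We construct the pairs $(P,\Phi)$ from $h$ by successive liftings, indexed by
$r\in(0,a)$. The $r$-th step lifts $P$ from $\fr/\fg_{y,r}$ to $\fr/\fg_{y,r+}$, and lifts
$\Phi$ by the terms of valuation $r-a$. It is governed by the complex
$$C_r=\bigl[\End(h)_r\overset{[\varphi,\cdot]}\longrightarrow\End(h)_{r-a}\otimes\omega\bigr],$$
where $\End(h)$ stands for the endomorphisms of the underlying graded bundle.

The space $H^2(C_r)$ is dual to $H^0(C_{a-r})$. By stability it vanishes unless
$a-r\in\BZ$, which happens for $m-1$ values of $r$. For these values the trace
identifies $H^2(C_r)$ with $H^1(X_k,\omega)$. It takes the obstruction to the
obstruction to lifting the $1$-form $\tr\Phi$ by one more power of $\varpi$, which is
zero.

So every step is unobstructed, and it multiplies the mass by
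$q^{-\chi(C_r)+\dim H^2(C_r)}$. We have $\chi(C_r)=\chi(\End(h)_r)+\chi(\End(h)_{a-r})$.
Thus the total mass is $q^{-2\chi(\fr/\fj)+m-1}$.

Finally, $\End(h)$ has no weights in $(0,\eps)$, because $n\eps<1$. Hence
$\fj=\varpi^{m-1}\fr$ and $\chi(\fr/\fj)=(m-1)n^2(1-g)$.
\end{proof}

\ssec{Proof of \thmref{dimension}}

If $y$ is a lattice $L$, then $\fg_{y,a}=\varpi^m\End(L)$. So $w(E,y,0)$ is a non-zero
multiple of $[f]$, where $f$ is the characteristic function of the point
$L/\varpi^mL$. Thus $\CS_m$ is contained in the span of the wave packets.

Conversely, let $(E,y,\varphi)$ be stable, with weights $0,\eps,\dots,j\eps$, and let
$L=E_{y,0}$. Since $n\eps<1$, we have
$$\varpi^m\End(L)\subset\fg_{y,a+}\subset\fg_{y,a}\subset\End(L).$$
So the direct image of $\psi_\varphi$ on $\Bun(\bO)$ depends only on the reduction
modulo $\varpi^m$, and the wave packet lies in $\CS_m$.

By \propref{spanning}, the map $\bigoplus_h\CW_h\to\CS_m$ is surjective. By
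\propref{orthogonal}, its composition with the map to $L^2(\bM)$ is injective. Hence
$\CS$ embeds into $L^2(\bM)$. The image contains the locally constant half-densities,
so it is dense.

By \propref{count}, $\dim\CS_m=q^{(m-1)N}|\CM^{\BG_m}(k)|$. The Bia{\l}ynicki-Birula
decomposition presents $\CM$ as a union of affine bundles of rank $N$ over the
components of $\CM^{\BG_m}$ (see \cite{GHS}). So $|\CM(k)|=q^N|\CM^{\BG_m}(k)|$. \qed

\medskip

\noindent{\it Remark.} We have shown that the non-zero wave packets of stable
strata, taken up to scalars, form an orthogonal basis of $\CS_m$. For $m=1$ there is
exactly one of them for each stable system of Hodge bundles on $X_k$.

\section{Proof of \propref{spanning}} \label{sect span}

\ssec{}

For a stratum $s$, let $A\subset h(s)$ be the graded Higgs subbundle of maximal slope
which has maximal rank. The {\it instability} of $s$ is the pair consisting of the
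slope and the rank of $A$, with the lexicographic order. Only finitely many values
lie below a given one, and the stable strata have the smallest value.

Let $s$ be unstable and put $B=h(s)/A$. Let $\CS'$ be the span of the wave packets of
strata of smaller instability. By induction, it is enough to prove that
$w(s)\in\CS'$. We write $\equiv$ for congruence modulo $\CS'$.

Let $A(\tau)$ be $A$ with its weights increased by $\tau$. Consider an extension of
graded Higgs bundles
$$0\to B\to h'\to A(\tau)\to0.$$
The bundle $A$ is semi-stable, and all subobjects of $B$ have smaller slope. So a
subobject of $h'$ has slope at most that of $A$, and in the case of equality it maps
injectively to $A(\tau)$. It follows that {\it either $h'$ is less unstable than $s$,
or the extension has a unique splitting}.

\ssec{Moving the norm}

Let $(E,y)$ be a normed bundle, and $A'\subset\gr_yE$ a graded subbundle. Choose
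locally a decomposition $E=\CA\oplus\CB$ of normed bundles with $\gr\CA=A'$, and
increase the valuation on $\CA$. The resulting norm is independent of the choices,
up to and including the first moment when a weight of $\CA$ reaches a weight of $\CB$.
We call this {\it moving $y$ along $A'$}.

Call $\tau\in\BR$ a {\it wall} if $\Hom(A(\tau),B)$ has a non-zero component of degree
$0$, $a$ or $-a$. If $\tau$ is not a wall, a {\it stratum at time $\tau$} is a stratum
with reduction $A(\tau)\oplus B$. Moving its norm along $A$ between two consecutive
walls changes neither $\fg_{y,a}$ nor the symbol. Hence it does not change the wave
packet.

By \lemref{relations}(c), $w(s)$ is a linear combination of wave packets at time $0+$.
They are obtained by twisting $s$ and moving its norm along $A$.

Let now $s_-=(E,y_-,\varphi)$ be a stratum at a time just before a wall $\tau$. Move its
norm to the wall, obtaining a norm $y$. Then $Q=\gr_yE$ is an extension of graded
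bundles
$$0\to B\to Q\to A(\tau)\to0.$$
Let $\gamma$ be a splitting of this extension, ignoring the Higgs fields. It defines a
block-diagonal Higgs field $\varphi_\gamma$ on $Q$. Moving $y$ along $\gamma(A)$, it also
defines a stratum $s_\gamma$ at time $\tau+$. Put
$$\fm_-=\Hom(B,A(\tau))_a,\qquad\fm_+=\Hom(A(\tau),B)_a,\qquad
c_\tau=q^{(\chi(\fm_-)-\chi(\fm_+))/2}.$$

\begin{lem} \label{wall}
We have
$$w(s_-)\equiv c_\tau\sum_\gamma\Av_t\ \psi_{\varphi_\gamma}(t)\,w(s_\gamma^t).$$
For each $\gamma$, one may take any random $t\in\bB(\fg_{y,a})$ whose class is uniformly
distributed in $H^1(\fm_+)$.
\end{lem}

\begin{proof}
The lattice $\fg_{y_-,a}$ consists of the sections of $\fg_{y,a}$ whose image in
$\End(Q)_a$ preserves $B$. The quotient is $\fm_-$. The symbol $\varphi$ kills
$\fg_{y,a+}\supset\fg_{y,a}^2$. Its extensions to $\fg_{y,a}$ are the Higgs fields on
$Q$ of degree $-a$ that preserve $B$ and induce the given fields on $A$ and $B$.

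Apply \lemref{relations}(b). The non-split extensions contribute elements of $\CS'$.
The split ones are the $\varphi_\gamma$, and these are pairwise distinct because the
splitting of Higgs bundles is unique. Thus
$$w(s_-)\equiv q^{\chi(\fm_-)/2}\sum_\gamma w(E,y,\varphi_\gamma).$$

The nil-lattice of $s_\gamma$ consists of the sections of $\fg_{y,a}$ whose image
preserves $\gamma(A)$, and the quotient is $\fm_+$. It remains to apply
\lemref{relations}(c).
\end{proof}

\ssec{Reduction to the triangular case}

By \lemref{wall}, for any $\tau>0$ which is not a wall, $w(s)$ is congruent to a linear
combination of wave packets at time $\tau$. We follow one more piece of data through
this process.

At time $0$ choose locally decompositions $E=\CA_U\oplus\CB_U$ with $\gr\CA_U=A$. Let
$u\geq0$ be a lower bound for the valuations of the maps $\CB_{U'}\to E/\CB_U$ on the
overlaps. When the norm moves, the $\CB_U$ remain normed direct summands. Their norms
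do not change, and the valuation on $E/\CB_U$ increases at unit speed, whichever
splittings $\gamma$ are chosen. So $u$ increases at unit speed. A twist by
$1+\fg_{y,a}$ replaces $u$ by $\min(u,a)$.

At a time $\tau>a$ we therefore have $u\geq a$. This means that $(E,y)$ is glued from
copies of a split normed bundle by a cocycle that preserves the summand $\CB$ modulo
$1+\fg_{y,a}$. Coherent sheaves on the curve have no $H^2$. So the class of this
cocycle modulo $1+\fg_{y,a}$ lifts to a cocycle that preserves $\CB$ exactly. By
\lemref{relations}(a), the passage to the new bundle multiplies the wave packet by a
scalar.

Hence it is enough to treat strata at time $\tau$ for which $E$ is an extension of
normed bundles
\begin{equation} \label{triangular}
0\to\CB\to E\to\CA(\tau)\to0.
\end{equation}
Here $\gr\CA=A$, $\gr\CB=B$, and $\CA(\tau)$ is $\CA$ with its valuation increased by
$\tau$.

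\ssec{}

Fix $\CA$ and $\CB$. Let $\fn_r\subset\Hom(\CA,\CB)$ be the lattice of maps of valuation
$\geq r$. Normed extensions \eqref{triangular} are the same as $\fn_\tau$-torsors $e$.
For $\tau$ not a wall, let $w_\tau(e)$ be the corresponding wave packet. The symbol
kills $\fn_{\tau+a}$. So by \lemref{relations}(a), $w_\tau(e)$ depends only on the class
of $e$ in $H^1(\fn_\tau/\fn_{\tau+a})$. Let $\ol w_\tau$ be its average over $e$.

At a wall $\tau$, the splittings $\gamma$ are the reductions $e'$ of $e$ to
$\fn_{\tau+}$. In \lemref{wall} we may take $t\in H^1(\fn_{\tau+a})$, and then
$\psi_{\varphi_\gamma}(t)=1$. Thus
\begin{equation} \label{recursion}
w_{\tau-}(e)\equiv c_\tau\sum_{e'}\ \Av_{t\in H^1(\fn_{\tau+a})}w_{\tau+}(e'+t).
\end{equation}

Average this over $e$. The resulting measure on $H^1(\fn_{\tau+})$ is
translation-invariant, and the average number of reductions is
$q^{\chi(\fn_\tau/\fn_{\tau+})}$. So
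$$\ol w_{\tau-}\equiv c_\tau\,q^{\chi(\Hom(A(\tau),B)_0)}\,\ol w_{\tau+}.$$
Over one period the exponents of $q$ add up to
$$\tfrac12\chi(B,A)-\tfrac12\chi(A,B)+\chi(A,B)=(1-g)\rk A\cdot\rk B\neq0.$$
On the other hand, $\CA(\tau+1)\simeq\CA(\tau)$, so $\ol w_{\tau+1}=\ol w_\tau$. Therefore
$\ol w_\tau\equiv0$ for all $\tau$.

Finally, choose $\tau$ so that neither $\tau$ nor $\tau+a$ is a wall. Then $w_\tau(e)$ is
the average of the $w_\tau(e+t)$ over $t\in H^1(\fn_{\tau+a})$. Apply \eqref{recursion} at
all the walls between $\tau$ and $\tau+a$. Each step commutes with the addition of
$\fn_{\tau+a}$-torsors. So $w_\tau(e)$ is congruent to the integral of $w_{\tau+a}$ against
a translation-invariant measure on $H^1(\fn_{\tau+a})$, that is, to a multiple of
$\ol w_{\tau+a}$. Hence $w_\tau(e)\equiv0$. \qed

\section{The Hall algebra of the special fiber} \label{sect Hall}

\ssec{}

Let $\sH=\bigoplus\sH_{r,e}$ be the space of finitely supported functions on the set of
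isomorphism classes of vector bundles on $X_k$, graded by rank and degree. Put
$\sH_r=\bigoplus_e\sH_{r,e}$. The Hall product is the following sum over subbundles:
$$(f*f')(E)=\sum_{A\subset E}q^{-\chi(A,E/A)/2}f(A)\,f'(E/A).$$
Up to a constant depending symmetrically on the ranks, this is the unitarily
normalized Eisenstein series. Let $[\sH,\sH]$ be the linear span of the commutators.

\begin{thm} \label{cocenter}
The map $f\mapsto[f]$ induces an isomorphism $\sH_{n,d}/[\sH,\sH]_{n,d}\simeq\CS_1$.
\end{thm}

\begin{proof}
Consider a pair of lattices $L\supset L'\supset\varpi L$ and the order
$\fa=\End(L)\cap\End(L')$. Put $A=L'/\varpi L$ and $B=L/L'$. Then $A$ is a subbundle of
$L/\varpi L$ with quotient $B$, and $B$ is a subbundle of $L'/\varpi L'$ with quotient
$A$. By \lemref{push}(a), the function $f(A)f'(B)$ on $\bB(\fa)$ has direct images
$f*f'$ and $f'*f$ under the two inclusions of orders. So the commutators lie in the
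kernel, in every degree.

Take $m=1$, so that $a=\eps<1/n$. We lift the wave packets to
$\sH_{n,d}/[\sH,\sH]_{n,d}$. The weights of a norm $y$ divide the circle $\BR/\BZ$ into at
most $n$ arcs, so one of the arcs is longer than $a$. Call the lattice $L=E_{y,r}$ a
{\it cut} if $r$ is an interior point of such an arc. In that case
$$\varpi\End(L)\subset\fg_{y,a+}\subset\fg_{y,a}\subset\End(L).$$
So the direct image of $\psi_\varphi$ on $\bB(\End(L))$ is an element of $\sH_{n,d}$.

Suppose $L\supset L'\supset\varpi L$ are two cuts. An endomorphism that maps $L$ to $L'$
and $L'$ to $\varpi L$ moves every weight across one of the two arcs. Hence it lies in
$\fg_{y,a+}$. So the direct image of $\psi_\varphi$ on $\bB(\fa)$ is a function of the
pair $(A,B)$. By the first paragraph, the two cuts give the same class $\wt w(s)$
modulo commutators.

The argument of \secref{sect span} applies to the classes $\wt w(s)$ without change.
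Indeed, a cut remains a cut as the norm moves between two walls. A cut at a wall is
also a cut for the neighbouring norms. The identities of \lemref{relations} hold for
direct images, and hence in $\sH_{n,d}$ once a common cut is chosen.

The characteristic function of a bundle on $X_k$ is a multiple of some
$\wt w(E,y,0)$. So $\sH_{n,d}/[\sH,\sH]_{n,d}$ is spanned by the classes of stable strata.
For $m=1$ we have $\fj=\fr$, so up to a scalar there is one such class for each $h$.
Their images in $\CS_1$ are linearly independent by \propref{orthogonal}.
\end{proof}

\section{The spectrum in depth zero} \label{sect spectrum}

\ssec{Hecke operators}

Let $x$ be a closed point of $X_k$ with residue field $k_x$ of order $q_x$. Let
$D\subset X$ be a divisor that is \'etale over $\bO$ and lifts $x$. For $1\leq i\leq n$,
let $\CZ$ classify the pairs $E'\subset E$ such that $E/E'$ is locally free of rank $i$
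on $D$.

Both projections of $\CZ$ to the stack of bundles are smooth and proper. Their
relative tangent bundles are dual to each other, once the normal bundle of $D$ is
trivialized over $\bO$. So the product of two half-densities is a density on
$\CZ(\bK)$. The Hecke operator of \cite{BK1} and \cite{EFK1}, suitably normalized, is
defined by
$$(T_{D,i}\,u,v)=q_x^{i(n-i)/2}\int_{\CZ(\bK)}u(E')\,\ol{v(E)}.$$
Its adjoint is given by the transposed correspondence.

A lattice $L$ in $E$ is the same as a lattice $L'$ in $E'$, and by properness the pair
is an $\bO$-point of $\CZ$. So $T_{D,i}[f]=[f']$, where $f'(L)$ is $q_x^{i(n-i)/2}$ times
the integral of $f(L')$ over the $\bO$-points of a Grassmannian; cf. \cite{BKPW}. In
particular, the Hecke operators preserve the filtration by $m$. For $f\in\sH_n$ we
find $T_{D,i}[f]=[T_{x,i}f]$, where
$$(T_{x,i}f)(E)=q_x^{-i(n-i)/2}\sum_{E/E'\simeq k_x^i}f(E')$$
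is the classical Hecke operator.

Let $\BT$ be the commutative algebra generated by the $T_{x,i}$ and the $T_{x,n}^{-1}$.
It is graded by $\deg T_{x,i}=i\deg x$. It acts on $\sH_n$ and preserves $[\sH,\sH]_n$.
By \propref{convergence}, which holds in every degree, $\sH_n$ carries the
semi-definite form $([f],[f'])$. For this form $T_{x,i}^*=T_{x,n-i}T_{x,n}^{-1}$, where
$T_{x,0}=1$. Thus the subalgebra $\BT_0$ of degree zero acts on $\CS_1$ by commuting
normal operators.

\ssec{Balanced local systems} \label{balanced}

Fix an isomorphism $\ol{\mathbb Q}_\ell\simeq\BC$, where $\ell$ is prime to $q$. By a
local system we mean a lisse Weil sheaf on $X_k$. The group $\BC^\times$ acts on local
systems by twisting with the characters $z^{\deg}$. We say that $\sigma$ has {\it no
self-twist} if its stabilizer is trivial.

By \cite{Laf}, the set $\Sigma_r$ of irreducible local systems of rank $r$ is a finite
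union of orbits with finite stabilizers. So it is an affine curve. Put
$$\wt\fX_n=\coprod_{n_1+\dots+n_r=n}\Sigma_{n_1}\times\dots\times\Sigma_{n_r}.$$
Its quotient $\fX_n$ by the permutations of the factors is the variety of semi-simple
local systems of rank $n$. Let $R=R_n$ be the ring of regular functions on $\fX_n$,
graded by the action of $\BC^\times$. For a rational function on $\wt\fX_n$, let $\Sym$
denote the sum over all the permutations.

There is a graded homomorphism $\BT\to R$, given by
$T_{x,i}(\sigma)=\tr(\on{Fr}_x,\wedge^i\sigma)$. By Chebotarev's theorem, $\BT$ separates
the points of $\fX_n$, and $\BT_0$ separates the orbits of $\BC^\times$.

\medskip

The canonical bundle of a curve over a finite field has a square root; fix one. For a
local system $\rho$ put
$$\Lambda(\rho)=\det(\rho)(\omega^{1/2})^{-1}\cdot L(\rho,0).$$
Here $L(\rho,s)$ is the $L$-function, and $\det(\rho)$ is regarded as a character of
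$\on{Pic}(X_k)$. The functions $\Lambda_{ij}=\Lambda(\sigma_i\otimes\sigma_j^\vee)$, $i\neq j$,
are rational functions of $(\sigma_1,\dots,\sigma_r)\in\wt\fX_n$. Put
$$\Delta=\Bigl(\prod_{j>1}\Lambda_{1j}-\prod_{j>1}\Lambda_{j1}\Bigr)\prod_{1<i<j}\Lambda_{ij},
\qquad J=\{\Sym(p\,\Delta)\ :\ p\in\CO(\wt\fX_n)\}.$$
Thus $J$ is an $R$-module of rational functions on $\fX_n$. We say that $\sigma\in\fX_n$
is {\it balanced} if it is a zero of the ideal $J\cap R$.

This definition is the extension of \eqref{Bethe} across the poles of the
$L$-functions. For $r=1$ we have $\Delta=0$, so the irreducible local systems are
balanced.

\begin{lem}
Let $\sigma=\bigoplus\sigma_i$ with $\sigma_i$ irreducible. Assume that for $i\neq j$ the
local system $\sigma_i$ is isomorphic neither to $\sigma_j$ nor to $\sigma_j(1)$. Then
$\sigma$ is balanced if and only if \eqref{Bethe} holds.
\end{lem}

\begin{proof}
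The $\Lambda_{ij}$ are regular at $\sigma$, and the permutations act freely on the
orderings of the $\sigma_i$. So $\sigma$ is balanced if and only if $\Delta$ vanishes at
every ordering.

Each $\sigma_i$ is pure of some real weight $w_i$ by \cite{Laf}. By Deligne's theorem on
weights, $\Lambda_{ij}=0$ implies $w_i=w_j-1$. Put any one constituent first, and arrange
the others by decreasing weight. Then the last factor of $\Delta$ is non-zero. Hence
$\sigma$ is balanced if and only if
$$\prod_{j\neq i}\Lambda_{ij}=\prod_{j\neq i}\Lambda_{ji}\quad\text{for all } i.$$

These equations are special cases of \eqref{Bethe}. Conversely, they imply that no
$\Lambda_{ij}$ vanishes: otherwise take a vanishing one with $w_i$ minimal, and the $i$-th
equation produces one with a smaller weight. Multiplying the equations over the
constituents of $\sigma'$ and cancelling, we get \eqref{Bethe}.
\end{proof}

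We can now state the main result.

\begin{thm} \label{main}
The space $\CS_1$ is an orthogonal direct sum of one-dimensional eigenspaces of
$\BT_0$, with distinct eigenvalues. These eigenvalues are exactly the characters
$T\mapsto T(\sigma)$, where $\sigma$ is a balanced local system of rank $n$ with no
self-twist, taken up to twist.
\end{thm}

By \cite{Sch} and \cite{MS}, $q^{-N}|\CM(k)|$ is the number of geometrically
indecomposable bundles of rank $n$ and degree $d$ on $X_k$. So \thmref{dimension} gives:

\begin{cor}
Up to twist, the number of balanced local systems of rank $n$ with no self-twist
equals $q^{-N}|\CM(k)|$. This is the number of geometrically indecomposable bundles of
rank $n$ and degree $d$.
\end{cor}

\noindent{\it Remark.} Let $n=2$, and let $A_1$ be the order of $\on{Pic}^0(X_k)$. Up to
twist, a family of sums $\chi_1\oplus\chi_2$ depends on one parameter $z\in\BC^\times$. If
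$\chi_1/\chi_2$ is geometrically non-trivial, the equation \eqref{Bethe} has $2g-2$ roots.
Otherwise it has $2g+1$ roots. One of them, $z=-1$, has a self-twist, and the others are
paired by $z\mapsto z^{-1}$. The total is $(g-1)A_1^2+A_1$. This agrees with the
difference, found in \cite{Yu}, between the number of indecomposable bundles and the
number of irreducible local systems.

\section{Proof of \thmref{main}} \label{sect proof}

\ssec{} \label{shuffle}

We recall the spectral description of $\sH$. For $f\in\sH_r$ and any function $\eta$ on
the bundles of rank $r$, put $\langle f,\eta\rangle=\sum_Ef(E)\eta(E)/|\Aut E|$.

Let $W\in\sH_{r,0}$ be the element such that $\langle W,\eta\rangle$ is the first Whittaker
coefficient of $\eta$, taken at the bundle $\bigoplus_i\omega^{(r+1-2i)/2}$. By the
Casselman--Shalika formula \cite{CS}, every value of the Whittaker function of $\eta$ has
the form $\langle TW,\eta\rangle$ with $T\in\BT$.

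For $\sigma\in\Sigma_r$, let $f_\sigma$ be the cuspidal function such that
$\langle Tf,f_\sigma\rangle=T(\sigma)\langle f,f_\sigma\rangle$ and
$\langle W,f_\sigma\rangle=1$. It exists and is unique by \cite{Laf} and multiplicity one.
We use the following facts. For the first two see \cite{KSV} and \cite{MW}; the third
is the formula of \cite{Sh} for the Whittaker coefficient of an Eisenstein series.

\smallskip

\noindent(i) The pairing with the $f_\sigma$ identifies the cuspidal part of $\sH_r$ with
$\CO(\Sigma_r)$, and the cuspidal parts generate $\sH$. So the product defines a surjection
$\Theta:\CO(\wt\fX_n)\to\sH_n$.

\smallskip

\noindent(ii) The series $\Eis=\prod_{i<j}\Lambda_{ij}\cdot f_{\sigma_1}*\dots*f_{\sigma_r}$
extends to a symmetric rational function of $(\sigma_1,\dots,\sigma_r)$. It is a Hecke
eigenfunction with eigenvalue $\bigoplus\sigma_i$. Up to a non-zero constant on each
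component of $\fX_n$,
$$\langle\Theta(p),\Eis\rangle=\Sym\Bigl(p\prod_{i<j}\Lambda_{ij}\Bigr).$$
An element of $\sH_n$ that pairs to zero with $\Eis$ is zero.

\smallskip

\noindent(iii) $\langle W,\Eis\rangle$ is an invertible regular function on $\fX_n$.

\smallskip

The formula in (ii) is Langlands' formula for the constant term. It takes this shape
because, by the functional equation, the intertwining factor
$q^{(1-g)\rk\rho}L(\rho,0)/L(\rho,1)$ equals $\Lambda(\rho)/\Lambda(\rho^\vee)$.

\medskip

So $f\mapsto\langle f,\Eis\rangle/\langle W,\Eis\rangle$ identifies $\sH_n$ with a graded
$R$-module of rational functions on $\fX_n$. The action of $\BT$ factors through $R$, and
$W$ becomes the function $1$. The space $[\sH,\sH]_n$ is spanned by the differences
between a product of cuspidal elements and the product with the first factor moved to
the end. By (ii), $[\sH,\sH]_n$ is identified with $J$.

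\begin{prop} \label{cyclic}
The space $\sH_{n,d}/[\sH,\sH]_{n,d}$ is spanned by the elements $TW$ with $T\in\BT_d$.
\end{prop}

\begin{proof}
Let $\eta$ be a function on the bundles of rank $n$ and degree $d$ which is orthogonal to
the commutators and to $\BT_dW$. We must show that $\eta=0$. Fix a line bundle $\mathcal L$
of degree $1$. Extend $\eta$ to the degrees $d+n\BZ$ so that it is invariant under
tensoring with $\mathcal L$, and by zero to the other degrees. We regard $\eta$ as a function
on $GL_n(\sF)\backslash GL_n(\BA)$, where $\sF$ is the function field of $X_k$. It has three
properties.

First, its Whittaker function vanishes. Second, since $\eta$ is orthogonal to the
commutators, its normalized constant terms along two opposite maximal parabolic
subgroups coincide.

Third, $\sH_{n,d}/[\sH,\sH]_{n,d}$ is finite-dimensional by Theorems \ref{dimension} and
\ref{cocenter}, so $\eta$ is killed by an ideal of finite codimension in $R_n$. The ring
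$R_{n-l}\otimes R_l$ is finite over $R_n$, and the product
$\sH_{n-l}\otimes\sH_l\to\sH_n$ is $R_n$-linear. Hence the constant term of $\eta$ on
$GL_{n-l}\times GL_l$ is killed by a non-zero polynomial in the central id\`ele of
$GL_{n-l}$ that corresponds to $\mathcal L$.

\medskip

For $1\leq l\leq n$ write $\sF^n=V\oplus\langle e_1,\dots,e_l\rangle$. For $1\leq i\leq l$, let
$U^l_i$ be the unipotent radical of the parabolic subgroup attached to the ordered
decomposition
$$(e_1,\dots,e_{i-1},\,V\oplus e_i,\,e_{i+1},\dots,e_l).$$
Let $\eta^l_i$ be the Fourier coefficient of $\eta$ along $U^l_i$, with respect to the
character given by the sum of the matrix entries $(e_j,e_{j+1})$. We prove by descending
induction on $l$ that $\eta^l_1=\eta^l_l=0$. For $l=n$ these are the Whittaker function,
and for $l=1$ they are $\eta$ itself.

Let $l<n$. Expand $\eta^l_1$ in a Fourier series along $\Hom(e_1,V)$. The non-trivial
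characters give translates of $\eta^{l+1}_1$, which vanish. So $\eta^l_1$ is obtained from the
constant term of $\eta$ along the parabolic $(V,\langle e_1,\dots,e_l\rangle)$ by taking the
Whittaker coefficient on $GL_l$. Expanding along $\Hom(V,e_l)$, we see in the same way that
$\eta^l_l$ is obtained from the constant term along the opposite parabolic.

Let $\cD_i$ be the space of functions on $GL(V)(\BA)$ spanned by the
$b\mapsto\eta^l_i(bg)$, $g\in GL_n(\BA)$. The second property and the Iwasawa decomposition
give
\begin{equation} \label{trace}
|\det|^{-l/2}\cD_1=|\det|^{l/2}\cD_l.
\end{equation}

Now we exchange roots. Let $C=U^l_i\cap U^l_{i+1}$ and $Y=\Hom(V,e_i)$. Then
$U^l_i=C\cdot\Hom(e_{i+1},V)$ and $U^l_{i+1}=C\cdot Y$. The commutator, followed by the
character of $C$, is a perfect pairing between $Y$ and $\Hom(e_{i+1},V)$. Expand the
coefficient of $\eta$ along $C$ in a Fourier series along $\Hom(e_{i+1},V)$, and integrate over
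$Y(\sF)\backslash Y(\BA)$. This gives
$$\eta^l_{i+1}(bg)=\int_{Y(\BA)}\eta^l_i(ybg)\,dy=|\det b|^{-1}\int_{Y(\BA)}\eta^l_i(byg)\,dy.$$
The function $g\eta$ is fixed by an open subgroup of $\Hom(e_{i+1},V)(\BA)$. Because of the
pairing, the last integrand is supported on a compact set independent of $b$. So the
integral is a finite sum, and $\cD_{i+1}\subset|\det|^{-1}\cD_i$.

Hence $\cD_l\subset|\det|^{1-l}\cD_1$. Together with \eqref{trace}, this gives
$$\cD_1\subset|\det|\cdot\cD_1.$$
By the third property, our central id\`ele acts on $\cD_1$ through a finite-dimensional
algebra. The finite set of its eigenvalues is contained in its own multiple by
$q^{\pm(n-l)}$, so it is empty. Thus $\cD_1=0$, and $\cD_l=0$ by \eqref{trace}.
\end{proof}

\ssec{}

By \thmref{cocenter}, \secref{shuffle} and \propref{cyclic}, we have an isomorphism of
$\BT_0$-modules
$$\CS_1\simeq\bigl(R/(J\cap R)\bigr)_d,$$
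and $\CS_1=\BT_d\,[W]$. The algebra $\BT_0$ acts on $\CS_1$ by commuting normal operators. So
$\CS_1$ is the orthogonal direct sum of its eigenspaces.

The ring $R$ has an invertible element of degree $n$, so the points of the spectrum of
its degree zero part are the orbits of $\BC^\times$ in $\fX_n$. The above isomorphism shows
that every eigenvalue has the form $T\mapsto T(\sigma)$ with $\sigma$ balanced.

Let $v\neq0$ be an eigenvector with this eigenvalue, and write $v=T[W]$ with $T\in\BT_d$.
Since $(v,v)=([W],T^*v)$ is non-zero, so is
$$(T^*v,T^*v)=(TT^*v,v)=T(\sigma)\,T^*(\sigma)\,(v,v).$$
In particular $T(\sigma)\neq0$. If $z\in\BC^\times$ stabilizes $\sigma$, it follows that $z^d=1$.
Looking at $\det\sigma$, we also get $z^n=1$. So $\sigma$ has no self-twist.

Let $v'=T'[W]$ be another eigenvector with the same eigenvalue. Then
$$(TT^*)\,v'=(T'T^*)\,v.$$
Both operators belong to $\BT_0$, and the first acts on the eigenspace by a non-zero scalar.
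So $v'$ is a multiple of $v$, and the eigenspace is a line.

Conversely, let $\sigma$ be balanced with no self-twist. Its orbit is closed and isomorphic to
$\BC^\times$. So some element of $R$ of degree $d$ does not vanish at $\sigma$. Evaluation at
$\sigma$ is then a non-zero functional on $(R/(J\cap R))_d$, on which $\BT_0$ acts by
$T\mapsto T(\sigma)$. Hence this character occurs in $\CS_1$. \qed

\end{document}
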